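\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\D{\mathbb D}
\newcommand\eps{\varepsilon}
\newcommand\vr{\varrho}
\newcommand\sw{\mathsf w}
\newcommand\se{\mathsf e}
\newcommand\sD{\mathsf D}
\newcommand\cE{\mathcal E}
\newcommand\av[1]{\langle #1\rangle}
\newcommand\step[2]{\smallskip{\bf Step #1.} {\it #2.}}
\allowdisplaybreaks

\title[Arbitrary gradient blow-up rates and sets]
{Arbitrary rates and arbitrary singular sets in gradient blow-up for superquadratic diffusive Hamilton-Jacobi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

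\begin{document}

\begin{abstract}
We study gradient blow-up (GBU) for $u_t=\Delta u+|\nabla u|^p$, $p>2$, with homogeneous Dirichlet conditions in a bounded domain of $\R^n$. For $n=1$ the GBU rates are known to be the positive integer powers of $(T-t)^{-1/(p-2)}$. For $n\ge2$ it has been an open problem to find an upper estimate of the rate valid for all solutions. We prove that there is none: for all $p>2$ and $n\ge 2$, the gradient can blow up faster than any given function of $T-t$, in a suitable $C^\infty$ domain. In the plane, the domain is uniformly convex and arbitrarily close to a disk.

More precisely, the rate can be prescribed. In domains of class $C^{2+1/(p-1)}$ we obtain in particular all the rates $(T-t)^{-q/(p-2)}$ with real $q\ge2$. The GBU set and the tangential profile can be prescribed as well: up to a diffeomorphism close to the identity, every nonempty compact subset of the circle is a GBU set in a $C^\infty$ convex domain. Finally, the singular times of the global viscosity solution can form a Cantor set or an interval, with no loss of boundary conditions.

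\smallskip
{\bf Keywords.} Diffusive Hamilton-Jacobi equation, gradient blow-up rate, blow-up set, tangential profile, moving singularity.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper is concerned with the problem
\be\label{pb}
\begin{cases}
u_t-\Delta u=|\nabla u|^p&\mbox{in }\Omega\times(0,T),\\
u=0&\mbox{on }\partial\Omega\times(0,T),\\
u(\cdot,0)=u_0&\mbox{in }\Omega,
\end{cases}
\ee
where $p>2$, $\Omega\subset\R^n$ is a bounded domain whose boundary has H\"older continuous curvature, and
$$u_0\in X_+:=\{\phi\in C^1(\overline\Omega);\ \phi\ge0,\ \phi_{|\partial\Omega}=0\}.$$
For large data the existence time $T=T(u_0)$ of the classical solution is finite \cite{Sou}. Then $u$ stays bounded while $\|\nabla u(t)\|_\infty\to\infty$, which is known as gradient blow-up (GBU). The points near which $\nabla u$ is unbounded form the GBU set, a compact subset of $\partial\Omega$ \cite{SZ}. We denote by $u_\nu$ the inner normal derivative and set $\beta=1/(p-1)$.

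Filippucci, Pucci and Souplet \cite{FPS} proved that the behavior in the normal direction is universal: at every GBU point, $u_\nu(\cdot,T)$ is equivalent to $\beta^\beta\,{\rm dist}(\cdot,\partial\Omega)^{-\beta}$ along the normal. As they point out in \cite[Remark~1.3(b)]{FPS}, this determines neither the time rate nor the behavior along the boundary. We address the two resulting questions.
\begin{itemize}
\item[(i)] How fast can $\|\nabla u(t)\|_\infty$ grow as $t\to T$?
\item[(ii)] Which GBU sets, and which tangential profiles, are possible?
\end{itemize}

We begin with the first one. The lower bound $\|\nabla u(t)\|_\infty\ge c(T-t)^{-1/(p-2)}$ always holds \cite{PS3}. For $n=1$, Mizoguchi and Souplet \cite{MS1} showed that every GBU solution satisfies
\be\label{quant}
\|u_x(t)\|_\infty\sim C(T-t)^{-q/(p-2)}\quad\hbox{for some integer }q\ge1 .
\ee
Our first result says that in higher dimensions there is no general upper bound, polynomial or otherwise.

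\begin{thm}\label{thmfast}
Let $p>2$, $n\ge2$, and let $\Lambda:(0,1]\to(0,\infty)$ be any continuous function. There exist a bounded $C^\infty$ domain $\Omega\subset\R^n$ and $u_0\in X_+$ such that $T<\infty$ and
$$\lim_{t\to T^-}\frac{\|\nabla u(t)\|_\infty}{\Lambda(T-t)}=\infty .$$
\end{thm}

This is a consequence of a more precise statement, in which the rate is prescribed. Let $\D$ be the unit disk. We call $\Omega\subset\R^2$ a {\it $\delta$-disk} if $\Omega=\Phi(\D)$ for a conformal map $\Phi\in C^{2+\beta}(\overline\D)$ with $\|\Phi-{\rm id}\|_{C^2}\le\delta$. It is a {\it smooth} $\delta$-disk if moreover $\Phi\in C^\infty(\overline\D)$. For small $\delta$ these domains are uniformly convex. For nonnegative functions of one variable we shall use the condition
\be\label{flat}
g\in C^\infty,\qquad |g^{(j)}|\le C_{j,\alpha}\,g^{1-\alpha}\quad\hbox{for all $j\ge1$ and $\alpha\in(0,1)$.}
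\ee
It is satisfied by $g=e^{-1/g_0}$ for every smooth $g_0\ge0$ on a compact interval or a circle.

\begin{thm}\label{thmrate}
Let $p>2$, $n=2$, $\delta>0$. Let $g\in C^2([0,1])$ be positive on $(0,1]$, with $g(0)=g'(0)=0$. There exist a $\delta$-disk $\Omega$ and $u_0\in X_+$ such that $T<\infty$, the GBU set is a single point, and
$$\lim_{t\to T^-}\big[g(T-t)\big]^{1/(p-2)}\,\|\nabla u(t)\|_\infty\quad\hbox{exists in }(0,\infty).$$
If $g$ satisfies \eqref{flat}, then $\Omega$ is a smooth $\delta$-disk.
\end{thm}

The choice $g(s)=s^q$ gives the rate $(T-t)^{-q/(p-2)}$ for every real $q\ge2$, so the quantization \eqref{quant} fails in the plane.

We turn to the second question. We write $f_1\asymp f_2$ if $f_1/f_2$ lies between two positive constants.

\begin{thm}\label{thmset}
Let $p>2$, $n=2$, $\delta>0$. Let $g\in C^2(\partial\D)$ satisfy $\min g=0$. There exist a $\delta$-disk $\Omega=\Phi(\D)$ and $u_0\in X_+$ such that $T<\infty$, the GBU set is $\Phi(\{g=0\})$, and
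$$u_\nu(\Phi(w),t)\asymp\big(T-t+g(w)\big)^{-1/(p-2)},\qquad w\in\partial\D,\ \ 0\le t<T.$$
If $g$ satisfies \eqref{flat}, then $\Omega$ is a smooth $\delta$-disk. In particular, for every nonempty compact set $K\subset\partial\D$ there is a smooth $\delta$-disk $\Phi(\D)$ in which $\Phi(K)$ is a GBU set.
\end{thm}

Finally, recall that $u$ extends to a unique global viscosity solution $\bar u$, for which the boundary condition is understood in a generalized sense \cite{BDL}. When $n=1$, there are only finitely many times at which $\bar u$ vanishes at an endpoint without being $C^1$ there \cite{MS2}. This is also special to one dimension.

\begin{thm}\label{thmtimes}
Let $p>2$, $n=2$, $\delta>0$, and let $K\subset\R$ be nonempty and compact. There exist a smooth $\delta$-disk $\Omega$, $u_0\in X_+$ and $T_1>0$ such that $\bar u=0$ pointwise on $\partial\Omega\times[0,T_1]$, and
$\{t\in[0,T_1];\ \|\nabla\bar u(t)\|_\infty=\infty\}$
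is an affine copy of $K$ contained in $(0,T_1)$.
\end{thm}

Theorems~\ref{thmrate}--\ref{thmtimes} will be proved at the same time for $n\ge3$. In that case the domain is the solid torus obtained by rotating a $\delta$-disk about a distant axis, the solution is rotationally symmetric, and each GBU point becomes an $(n-2)$-sphere.

\begin{rem}
(a) The upper estimate $C(T-t)^{-1/(p-2)}$ was conjectured in \cite{CG}. For time-increasing solutions it was proved in \cite{GH} when $n=1$, and in \cite{AS} for convex domains when $p<3$, and for balls and annuli when $p\le3$. Single-point GBU was obtained in \cite{LS,Es}. For $p\le3$ and under symmetry assumptions, Porretta and Souplet \cite{PS1} found the tangential profile $|x|^{-2/(p-2)}$, which corresponds to a quadratic zero of $g$ in Theorem~\ref{thmset}. That theorem confirms the expectation, stated in \cite{FPS}, that the tangential profile is not universal.

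(b) Continua of blow-up rates are known for wave equations, starting with \cite{KST}, where they are produced by data of limited smoothness. The idea of creating an arbitrary closed singular set by a smooth perturbation of the setting appears in Schaeffer's examples for the obstacle problem \cite{Sch}, in Simon's work on stable minimal hypersurfaces \cite{Sim}, and in \cite{Ts} for mean curvature flow. There one adjusts an obstacle or a metric. Here the equation and the boundary values are fixed, and we adjust the time-independent boundary curve.

(c) The domain depends on the prescribed behavior. We do not know whether superpolynomial rates, or Cantor GBU sets, can occur in an analytic domain. The noninteger powers in Theorem~\ref{thmrate} are obtained in $C^{2+\beta}$ domains, which is the regularity class of \cite{FPS,AS}. The exponents $1<q<2$ are not covered.
\end{rem}

\begin{rem}
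Let us describe the mechanism. We work with solutions that are close to the singular steady profile along the whole boundary. The linearized operator is then a Bessel heat operator, as in \cite{MS1}. We show that a multiple $h$ of $u_\nu^{2-p}$ is approximately $P^0(x,t)+\psi(x)$, where $x$ is the coordinate along the boundary, $P^0$ is the trace of a solution of the linearized equation, and $\psi$ is essentially a derivative of order $\beta$ of the boundary curve. The link between $\psi$ and the curve is an extension problem of the type in \cite{CS}. We take $P^0=1-\cos(x-t)$ and adjust $\psi$ so that
$$h\asymp(t-\tau(x))^2+g(|t|),\qquad \tau(x)\approx x .$$
The maximum of the gradient thus travels along the boundary at finite speed. It visits each point only once, so a function of $x$ suffices to govern its height as a function of $t$. (For moving singularities of the equation $u_t=\Delta u+u^p$, see \cite{SY}.)

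Since $g$ may be smaller than any given function, the nonlinear error must be cancelled exactly along the path. We do this by a degree argument. The other main point is to show that the resulting curve is $C^\infty$, although the solution is almost singular on it.
\end{rem}

In Section~2 we introduce a family of domains and solutions, and we state the basic estimates in Proposition~\ref{base}. In Section~3 we select the domain and prove the theorems, assuming these estimates and a regularity result, Proposition~\ref{smooth}. The two propositions are proved in Sections~4 and~5. The appendix contains the proof of a lemma on the linearized equation.

\section{A family of almost singular solutions}

We use the notation
$$\gamma=\frac1{1-\beta},\qquad \mu=\min(\beta,1-\beta),\qquad\theta=\frac\beta4,\qquad U(y)=c_py^{1-\beta},\quad c_p=\gamma\beta^\beta .$$
Thus $U''+U'^p=0$ and $pU'^{p-1}=(1+\beta)/y$. In the variables $(x,y)$, with $e_2=(0,1)$, put
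$$\mathcal B=\Delta+\frac{1+\beta}y\,\partial_y,\qquad \Gamma_\infty=(2U'+pU'^{p-1}U)e_2=(3-\beta)c_p\,y^{-\beta}e_2 .$$
Let $\eps>0$ be small, with $1/\eps$ an integer. The map $w=e^{i\eps(x+iy)}$ identifies $\T\times(0,\infty)$, where $\T=\R/(2\pi\eps^{-1}\mathbb Z)$, with the punctured unit disk. We write $\|\cdot\|_j$ for the norm of $C^j(\T)$. In Sections~2--4, constants are independent of $\eps$, and $o(1)$ denotes a quantity that tends to $0$ with $\eps$, uniformly in the other variables.

\subsection*{The domain}
Let $m_0$ be the multiple of $s^{\beta/2}K_{\beta/2}(s)$ with $m_0(0)=1$, where $K_{\beta/2}$ is the modified Bessel function. It solves $m_0''+\frac{1-\beta}s m_0'=m_0$ and decays exponentially. Also $m_0(s)=f_1(s^2)-c_\beta s^\beta f_2(s^2)$, with $f_i$ entire, $f_i(0)=1$ and $c_\beta>0$. Then
$$m(s):=\frac{(1+s)e^{-s}-m_0(s)}{c_\beta s^\beta}=1+O(s^{2-\beta})\quad\hbox{solves}\quad m''+\frac{1+\beta}sm'-m=-\frac{3-\beta}{c_\beta}s^{-\beta}e^{-s}.$$
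For $\psi\in C^2(\T)$ define, by Fourier series,
$$\Psi=m(y|\partial_x|)\psi,\qquad \ell=(c_pc_\beta)^{-1}|\partial_x|^{1-\beta}e^{-y|\partial_x|}\psi .$$
Then $\ell$ is harmonic, $\Psi(x,0)=\psi(x)$ and $\mathcal B\Psi=\Gamma_\infty\cdot\nabla\ell$. Let $\ell^*$ be the harmonic conjugate of $\ell$ that vanishes at $w=0$. We have
\begin{gather}
|\nabla^{i+j}(\ell,\ell^*)|\le Cy^{\beta-1-i}\|\psi\|_j,\qquad |\nabla^i\partial_x^j\Psi|\le Cy^{-i}\|\psi\|_j,\qquad |\partial_x^{j}(\Psi-\psi)|\le Cy\|\psi\|_{j+1},\label{M1}\\
|\nabla^{j}(\ell,\ell^*)|\le C\|\psi\|_{j}^\beta\|\psi\|_{j+1}^{1-\beta},\qquad |\Psi_y|\le Cy^{1-\beta}\|\psi\|_2 .\label{M2}
\end{gather}
Indeed, a function $\mathfrak m$ with $|s^l\mathfrak m^{(l)}(s)|\le C\min(|s|,|s|^{-1})^c$ for $l\le2$ is the Fourier transform of an integrable function, by dyadic decomposition. Hence $\mathfrak m(-iy\partial_x)$ is uniformly bounded on $L^\infty$. Up to a multiple of $e^{-|s|}$, all the multipliers in \eqref{M1} are of this kind, and so is $|s|^{\beta-1}m'(|s|)$. The first bound in \eqref{M2} follows by integrating \eqref{M1} in $y$. It controls $|\partial_x|^{2-\beta}\psi$, and this gives the second one.

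Set
$$\Phi(w)=\int_0^w e^{\eps\gamma(\ell+i\ell^*)}\,dw,\qquad\lambda=\eps\big(\ell-(1-\beta)y\big),\qquad A=\nabla\lambda,\qquad J=e^{\gamma\lambda}.$$
By \eqref{M1}, $\Phi\in C^{2+\beta}(\overline\D)$. Since $|w\Phi''/\Phi'|=\gamma|\nabla\ell|$, we have $\|\Phi-{\rm id}\|_{C^2}\le C\|\psi\|_2$. So $\Phi(\D)$ is a $\delta$-disk if $\|\psi\|_2$ is small, and a smooth one if also $\psi\in C^\infty$. We work in the dilated domain $\Omega_\psi=\eps^{-1}\Phi(\D)$, on which $(x,y)$ are conformal coordinates with length element $J$.

If $n\ge3$, we let instead $\Omega_\psi=\{(X',X_n);\ |X'|-\eps^{-2}+iX_n\in\eps^{-1}\Phi(\D)\}$ and consider functions of $(|X'|,X_n)$. In all dimensions the Laplacian becomes $J^{-2}(\Delta+E\cdot\nabla)$, where $E=(n-2)\nabla\log(\eps^{-2}+\eps^{-1}{\rm Re}\,\Phi)$. If $\|\psi\|_2\le1$, then $|A|\le C\eps$ and $|E|\le C\eps^2$. For $y\le2$ and $j=1,2$ we also have
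\be\label{coef}
|\partial_x^jA|\le C\eps A_j,\qquad |\partial_x^jJ^2|+\eps^{-1}|\partial_x^jE|\le C\eps A_{j-1},\qquad (A_0,A_1,A_2):=(1,y^{\beta-1},y^{\beta-2}).
\ee
Writing $u=e^\lambda v$ turns the equation in \eqref{pb} into $J^2v_t=\Delta v+\mathcal N(v)$, where
$$\mathcal N(v)=|Q|^p+A\cdot(\nabla v+Q)+E\cdot Q,\qquad Q=\nabla v+vA .$$
The length of the Euclidean gradient of $u$ is $J^{-\beta}|Q|$.

\subsection*{The solution}
Let $\mathcal J_\zeta$ be the even entire solution of $\mathcal J''+\frac{1+\beta}y\mathcal J'=\zeta\mathcal J$ with $\mathcal J_\zeta(0)=1$. For $|\zeta|\le4$ all its derivatives are $O(e^{2y})$ on $y\ge0$. We treat two cases in parallel. In each of them we fix a final time $t_1$, a solution $P$ of $P_t=\mathcal BP$, a function $\omega$, and sets $\mathcal D_1,\mathcal D_2$ of derivatives. A superscript $0$ denotes the trace on $\{y=0\}$.

{\it Case I} (for Theorems~\ref{thmrate} and \ref{thmtimes}). We take $t_1=1$ and
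$$P=1-{\rm Re}\big(e^{i(x-t)}\mathcal J_{1-i}(y)\big),\quad P^0=1-\cos(x-t),\quad\mathcal D_1=\{\partial_x,\partial_t\},\quad\mathcal D_2=\{\partial_x^2,\partial_x\partial_t,\partial_t^2\}.$$
The function $\omega(x)$ is smooth, even, nondecreasing in $|x|$ and small in $C^2$. It vanishes exactly on $[-\frac14,\frac14]$ and is constant for $|x|\ge\frac12$. We view it as a function on $\T$.

{\it Case II} (for Theorem~\ref{thmset}). We take $t_1=0$, $\omega=0$ and
$$P=1-e^t\mathcal J_1(y),\quad P^0=1-e^t,\quad \mathcal D_1=\{\partial_x\},\quad\mathcal D_2=\{\partial_x^2,\partial_t\}.$$

The symbol $D_i$ stands for any element of $\mathcal D_i$, and $D_0$ for the identity. Fix a smooth nondecreasing function $\chi_0(t)$, equal to $0$ for $t\le-2$ and to $1$ for $t\ge-1$. Put
$$F_1=P+\Psi-\frac{(3-\beta)(1-\beta)c_p}{2(2-\beta)}\,y^{2-\beta},\qquad F=1+\chi_0(F_1-1).$$
Then $F^0=P^0+\psi$ for $t\ge-1$, and
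\be\label{eqF}
\eps(\mathcal B-\partial_t)F=\chi_0\,\Gamma_\infty\cdot A-\eps\chi_0'(F_1-1).
\ee
We call $\psi$ {\it admissible} if $\|\psi-\omega\|_2\le\delta_1$. Here $\omega$ and $\delta_1>0$ are fixed, independently of $\eps$, so that for admissible $\psi$ the set $\Phi(\D)$ is a $\delta$-disk, $|F^0|\le3$ for $t\le t_1$, and
\be\label{ends}
F^0\ge c>0\quad\hbox{for $t\le-1$ and, in Case I, for $\tfrac34\le t\le1$.}
\ee

The initial data for \eqref{pb} will be the state at time $-1$ of a forced evolution. Let
$$U(a_*)=\eps,\qquad v_*=U(y+a_*)-\eps,\qquad R=\tfrac1{10}\log(1/\eps),\qquad u_*=\chi_1e^\lambda v_*+(1-\chi_1)U(R),$$
where $\chi_1$ is a fixed cutoff function of $y/R$, equal to $1$ for $y\le R$ and to $0$ for $y\ge2R$. Let $u$ be the maximal classical solution in $\Omega_\psi$ of
\be\label{forced}
u_t-\Delta u-|\nabla u|^p=-(1-\chi_0)\big(\Delta u_*+|\nabla u_*|^p\big)-\eps\chi_0'\chi_1J^{-2}e^\lambda(F_1-1),
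\ee
with $u=0$ on $\partial\Omega_\psi$ and $u=u_*$ for $t\le-2$. In \eqref{forced} the derivatives are Euclidean. The right-hand side vanishes for $t\ge-1$. As $v_*(0)=0$, \eqref{M1} gives $u_*\in C^{2+\beta}$. By Schauder theory (we refer to \cite{Li} for standard parabolic estimates), $u$ and $u_t$ belong to $C^{2+\beta,1+\beta/2}$ up to the boundary, and $u$ exists as long as its gradient is bounded. The derivatives of $v=e^{-\lambda}u$ of order at most two in $(x,t)$ are therefore continuous up to $y=0$, and vanish there. For $y\le R$,
\be\label{eqv}
J^2v_t=\Delta v+\mathcal N(v)+f,\qquad f=-(1-\chi_0)(\Gamma_*\cdot A+\tilde f)-\eps\chi_0'(F_1-1).
\ee
Here $\Gamma_*=(2v_*'+pv_*'^{\,p-1}v_*)e_2$, and $\tilde f=v_*''+\mathcal N(v_*)-\Gamma_*\cdot A$ is a Taylor remainder. We have
\be\label{Gstar}
\begin{gathered}
|\Gamma_*|\le C(y+a_*)^{-\beta},\qquad|\Gamma_*-\Gamma_\infty|\le Cy^{-\beta}(a_*/y)^{1-\beta},\qquad |\tilde f|\le C\eps^2\big(y+(y+a_*)^{-\beta}\big),\\
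|\tilde f_x|\le C\eps^2(y+a_*)^{-\beta}\quad\hbox{and}\quad|\tilde f_{xx}|\le C\eps^2/y\quad\hbox{for }y\le2 .
\end{gathered}
\ee

Define the thickness $a(x,t)$ of the boundary layer, and the functions $h,d,r,G$, by
\be\label{defh}
v_y(x,0,t)=U'(a),\qquad h=\frac{U(a)}\eps,\qquad d=y+a,\qquad v=U(y)-\eps F+\eps r,\qquad G=F^0-r .
\ee
(We shall see that $v_y(x,0,t)>0$.) Thus $v_y(x,0,t)^{2-p}=(p-2)\eps h$, and GBU occurs where $h$ tends to zero. We call $\{y\ge\eps^{1/2}h\}$ the {\it outer region}. The next proposition says that $G$ measures $h$ there, and that the remainder $r$ has small second derivatives there, however small $h$ is.

\begin{prop}\label{base}
Let $\eps$ be small and $\psi$ admissible. Suppose that $u$ is classical up to and including a time $t_*\le t_1$. Then $u\ge0$, and $|\nabla u|\le C$ where $y\ge1$. For $0<y\le1$ and $t\le t_*$,
\begin{gather}
Q=U'(d)e_2+O(\eps),\qquad |v_t|\le C\eps,\qquad h=F^0+o(1),\label{B1}\\
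|G-h|\le h(a/y)^\beta+Cyd^\mu,\label{B2}\\
(1-o(1))\min(h,\eps^{-1/2}y)-Cyd^\mu\le G\le h+Cyd^\mu .\label{B3}
\end{gather}
Moreover $r=o(1)$ for $\eps^{1/2}\le y\le1$, and each derivative of $r$ is bounded by $C(y_0)\eps^{\beta/2}$ for $0<y_0\le y\le1$. If $t_*=t_1$, then also
\be\label{B4}
|D_1G|\le C(h+y)^{1/2},\qquad|D_2G|\le C,\qquad\hbox{and }\ D_2r=o(1)\ \hbox{ in the outer region.}
\ee
\end{prop}

\section{Proof of Theorems~\ref{thmfast}--\ref{thmtimes}}

We first construct solutions for which the minimum of $h$ is about $g+\sigma$, with $\sigma>0$. The parameters are chosen in the following order. First take $\sigma_1\in(0,\delta_1/2)$ small. In Case I, take a closed interval $I\subset[-\frac13,\frac13]$ containing $[-\frac14,\frac14]$ in its interior, such that $\omega+|\omega''|\le\sigma_1^4$ on $I$. Take also a cutoff $0\le\chi\le1$, supported in the interior of $I$ and equal to $1$ near $[-\frac14,\frac14]$. In Case II put $I=\T$. Next take $\eps\le\sigma_1^4$ small; the terms $o(1)$ may depend on $\sigma_1$ and $\chi$. Finally let $g\ge0$ be smooth with $\|g\|_{C^2}\le\eps$. It is a function of $t\in\R$ in Case I and of $x\in\T$ in Case II.

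For $0<\sigma\le\sigma_1$ put
$$\eta=\omega+g+\sigma,\qquad\av W(x,t)=\int W\big(x,s\,\eta(x,t),t\big)\,\vartheta(s)\,ds,$$
where $0\le\vartheta\in C_c^\infty(1,2)$ is fixed with integral $1$. If $D$ is a vector field in $(x,t)$, then
\be\label{avg}
D\av W=\av{DW}+(D\log\eta)\av{y\partial_yW},\qquad|\av{(y\partial_y)^lW}|\le C_l\sup_{\eta\le y\le2\eta}|W|,
\ee
the second by integration by parts.

\begin{prop}\label{fixed}
For each $\sigma\in(0,\sigma_1]$ there is a smooth admissible $\psi=\psi_\sigma$ such that $u$ is classical up to $t_1$ and the following holds, with constants independent of $\eps$, $g$ and $\sigma$.

In Case I, $h\ge c$ for $x\notin I$. There is a smooth function $\tau$ on $I$, with $\tau(x)=x+o(1)$ and $\frac12\le\tau'\le2$, such that
\begin{gather}
h\asymp(t-\tau(x))^2+\eta\quad\hbox{on }I\times[-1,1],\label{hI}\\
\av G\ge\eta\quad\hbox{on }[-\tfrac14,\tfrac14]\times[-1,1],\quad\hbox{with equality for }t=\tau(x).\label{touch}
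\end{gather}

In Case II, $h\asymp|t|+\eta$ on $\T\times[-1,0]$, and $\av G=\eta$ for $t=0$.
\end{prop}

\begin{prop}\label{smooth}
Assume \eqref{flat}. In Case I, require it only on $[-1,1]$, and assume that $g>0$ for $\frac1{10}<|t|\le1$. Then $\sup_\sigma\|\psi_\sigma\|_k<\infty$ for every $k$.
\end{prop}

The proof of Proposition~\ref{smooth} is postponed to Section~5.

\begin{proof}[Proof of Proposition~\ref{fixed}]
For $\|\varphi\|_2\le\sigma_1/2$ such that $u$ is classical up to $t_1$, where $\psi$ is given below, we set
$$\begin{array}{llll}
\hbox{Case I:}&\psi=\omega+\sigma+\varphi,&S=\av r-P^0+g,&\mathcal T(\sigma,\varphi)=\chi M,\quad M(x)=\displaystyle\max_{|t|\le1}S(x,t);\\[2mm]
\hbox{Case II:}&\psi=g+\sigma+\varphi,&S=\av r-P^0,&\mathcal T(\sigma,\varphi)=S(\cdot,0).
\end{array}$$
In both cases $\av G-\eta=\varphi-S$ for $t\ge-1$. We look for a fixed point of $\mathcal T(\sigma,\cdot)$.

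\step1{Consequences of Proposition~\ref{base}}
Let $x\in I$ and $-1\le t\le t_1$. Then $\eta\le2\sigma_1$, so for small $\sigma_1$, \eqref{B3} gives
\be\label{impl}
\av G\ge\tfrac9{10}\eta\ \Longrightarrow\ h\ge\eta/2,\qquad\qquad\av G\le\tfrac{11}{10}\eta\ \Longrightarrow\ h\le2\eta .
\ee
We have $\omega'^2\le2\sigma_1^4\omega$ on $I$ and $g'^2\le2\eps g$. Hence $|D\eta|^2/\eta+|DD'\eta|\le C\sigma_1^4$ for $D,D'\in\mathcal D_1$. Apply \eqref{avg} twice to $r$, and use $r_y=-G_y$, \eqref{B3} and \eqref{B4}. For each fixed $K\ge1$ we get
\be\label{D2r}
|DD'\av r|\le CK\sigma_1^2+o(1)\quad\hbox{wherever }h\le K\eta .
\ee
In Case I we also have, for $|t|,|t'|\le1$,
\be\label{two}
h(x,t')\le C\big(h(x,t)+|t-t'|^2\big),\qquad h(x,t)+h(x,t')\ge c|t-t'|^2 .
\ee
For the first inequality take $y=h(x,t)+|t-t'|^2$, which we may assume to be at most $1$. Taylor's formula and \eqref{B4} give $G(x,y,t')\le Cy$, and we apply \eqref{B3}. If the second one fails, take $y=c|t-t'|^2$. By the first one, the segment from $(x,y,t)$ to $(x,y,t')$ lies in the outer region, so $G_{tt}\ge\cos\frac43-o(1)\ge\frac15$ on it. At its midpoint we get $-Cy\le G\le Cy-|t-t'|^2/40$, which is impossible for small $c$.

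\step2{Fixed points in Case I}
Let $\varphi=\chi M$. Then $\min_t(\av G-\eta)=(\chi-1)M$, and $\min_th=\psi+o(1)$ by \eqref{B1}. For $x\notin I$ we have $\varphi=0$, so $h\ge c$.

Let $x\in I$ and let $\tau$ be any maximum point of $S(x,\cdot)$. We claim that $M(x)=o(1)$ and $\tau=x+o(1)$. If $\omega(x)+\sigma\ge\eps^{1/2}$, this holds because $\av r=o(1)$. Otherwise $\chi(x)=1$ and $\eta=o(1)$, so $h(x,\tau)=o(1)$ by \eqref{impl}. Hence $\psi(x)=o(1)$, and so $M=\varphi=o(1)$ and $P^0(x,\tau)=o(1)$. The claim follows.

Since $\omega\ge c$ where $\chi\ne1$, we obtain $(\chi-1)M=o(1)\,\omega$. By \eqref{impl}, $h\ge\eta/2$ on $I\times[-1,1]$, and $h\le2\eta$ at $(x,\tau)$. As $|\partial_t\sqrt\eta|\le\sqrt\eps$, \eqref{two} now gives \eqref{hI} for this $\tau$. A second maximum point would therefore lie within $C\eta(x,\tau)^{1/2}$ of $\tau$. Between the two we would have $h\le C\eta$, hence $S_{tt}<0$ by \eqref{D2r}. So $\tau=\tau(x)$ is unique, and it is nondegenerate.

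By the implicit function theorem, $\tau$ and $M$ are smooth. The Hessian of $P^0$ has zero determinant, so \eqref{D2r} gives
$$S_{tt}\le-\frac12,\qquad\tau'=-\frac{S_{xt}}{S_{tt}}=1+O(\sigma_1^2),\qquad M''=S_{xx}-\frac{S_{xt}^2}{S_{tt}}=O(\sigma_1^2)$$
at $(x,\tau(x))$. By interpolation $M'=o(1)$. Therefore $\|\varphi\|_2\le C\sigma_1^2+o(1)\le\sigma_1/4$.

\step3{Fixed points in Case II}
Now $\av G=\eta$ at $t=0$, so $\eta/2\le h(x,0)\le2\eta$. We have $\varphi=o(1)$. Indeed, use $\varphi=\av r(\cdot,0)$ where $\eta\ge\eps^{1/2}$, and $\psi=h(\cdot,0)+o(1)$ elsewhere. By \eqref{D2r} we get again $\|\varphi\|_2\le\sigma_1/4$.

Let $-1\le t\le0$. The bound $|G_t|\le C$, together with \eqref{B3} at the height $|t|+\eta$ if this is at most $1$, gives $h\le C(|t|+\eta)$. So for $y=c(|t|+\eta)$, the segment from $(x,y,t)$ to $(x,y,0)$ lies in the outer region, and $G_t\le-\frac13$ on it. Thus
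$$h(x,t)+Cy\ge G(x,y,t)\ge G(x,y,0)+|t|/3\ge(\eta+|t|)/3-Cy .$$
For small $c$ this proves $h\asymp|t|+\eta$.

\step4{Existence}
Let $\mathcal O$ be the set of $(\sigma,\varphi)\in(0,\sigma_1]\times C^2(\T)$ such that $\|\varphi\|_2<\sigma_1/2$ and $u$ is classical up to $t_1$. In Case I we also require that, for each $x\in I$, the maximum point of $S(x,\cdot)$ be unique, interior and nondegenerate. By continuous dependence, $\mathcal O$ is relatively open and $\mathcal T$ is continuous on it. Since $S$ involves $r$ only at heights $y\ge\sigma$, the map $\mathcal T$ has smooth values and is locally bounded in $C^3$, hence locally compact.

For $\sigma=\sigma_1$ and any $\|\varphi\|_2\le\sigma_1/2$, we have $F^0\ge\sigma_1/2$. Then \eqref{B1} bounds the gradient, so $u$ is classical up to $t_1$. Also $\av r=o(1)$ in $C^2$. So the whole open ball lies in $\mathcal O$ and $\|\mathcal T\|_2=o(1)$ on it. The fixed point index of $\mathcal T(\sigma_1,\cdot)$ is thus $1$.

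For $\sigma_0>0$, the fixed points with $\sigma\ge\sigma_0$ are bounded in $C^3$ and satisfy $h\ge c\sigma_0$, so the gradients of the solutions are uniformly bounded. Any limit of them is therefore a fixed point, and it lies in $\mathcal O$ by Steps~2 and~3. These fixed points thus form a compact subset of $\mathcal O$. By homotopy invariance of the index \cite{GD}, there is a fixed point for $\sigma=\sigma_0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thmrate}--\ref{thmtimes}]
Fix $\eps$. We apply Proposition~\ref{fixed} to a function $\hat g$, defined as follows and multiplied by a small positive constant so that $\|\hat g\|_{C^2}\le\eps$.
\begin{itemize}
\item For Theorem~\ref{thmrate}, $\hat g(t)=g(\eps^2|t|)$ on $[-1,1]$, cut off outside.
\item For Theorem~\ref{thmset}, $\hat g(x)=g(e^{i\eps x})$.
\item For Theorem~\ref{thmtimes}, $\hat g$ satisfies \eqref{flat}, and its zero set is an affine copy of $K$ in $[-\frac1{10},\frac1{10}]$.
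\end{itemize}
Let $\sigma\to0$. If $\hat g$ is not smooth, use mollifications converging to it at the same time. Along a subsequence, $\psi$ converges in $C^1$ and $\tau$ uniformly. The maps $\Phi$ converge in $C^2$ and stay bounded in $C^{2+\beta}$. The limit $\Phi(\D)$ is a $\delta$-disk. Under \eqref{flat} it is smooth, by Proposition~\ref{smooth}.

By \eqref{B1} and parabolic estimates, the solutions converge uniformly on $\overline\D\times[-1,t_1]$. Their gradients converge in the interior, and also near every boundary point at which $h$ stays bounded below. At the other boundary points $h\to0$, by the two-sided bounds of Proposition~\ref{fixed}. So the limit $u\ge0$ is continuous, vanishes on the boundary, and solves the equation in \eqref{pb}. It satisfies \eqref{B1}, \eqref{B2} and the bounds and identities of Proposition~\ref{fixed} with $\sigma=0$, those involving $\av G$ wherever $\eta>0$. By \eqref{B1}, its gradient is unbounded exactly near the zeros of $h$, and $u(\cdot,-1)\in X_+$.

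The function $\eps^{1-\beta}u(X/\eps,\,t/\eps^2-1)$ solves \eqref{pb} in $\Omega=\eps\Omega_\psi$. Theorem~\ref{thmset} now follows, with $T=\eps^2$, from $h\asymp|t|+\hat g$. For its last assertion take $g=e^{-1/g_0}$, with $g_0\ge0$ smooth and vanishing exactly on $K$. In the setting of Theorem~\ref{thmtimes}, the rescaled function is the viscosity solution up to $T_1=2\eps^2$, by uniqueness \cite{BDL}. By \eqref{hI}, $\min_xh(x,t)=0$ if and only if $\hat g(t)=0$. This proves Theorem~\ref{thmtimes}.

In the setting of Theorem~\ref{thmrate}, the only zero of $h$ is $(x_0,0)$, where $\tau(x_0)=0$. For $t<0$ close to $0$, the minimum of $h(\cdot,t)$ is comparable to $\hat g(t)$ and is attained near $x_0$, where $\eta=\hat g$. Wherever $h\le C\hat g$ we have $a\le C\hat g^\gamma$, so $\av G-h=o(\hat g(t))$ as $t\to0$, by \eqref{B2}. Thus \eqref{touch} gives $\min_xh(x,t)\sim\hat g(t)$. By \eqref{B1},
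$$\|\nabla u(t)\|_\infty\sim J(x_0,0)^{-\beta}\big((p-2)\eps\,\hat g(t)\big)^{-1/(p-2)}\quad\hbox{as }t\to0^- .$$
After rescaling, this is the assertion of Theorem~\ref{thmrate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmfast}]
Choose $g_0\in C^\infty([0,1])$ with $g_0(0)=0$ and $0<g_0\le\Lambda^{2-p}$ on $(0,1]$. Apply Theorem~\ref{thmrate}, or its version for $n\ge3$, to $g=e^{-1/g_0}=o(g_0)$.
\end{proof}

\section{Proof of Proposition~\ref{base}}

Define $a_1$ by $U(a_1)=4\eps$. We first work under the assumption
\be\label{H}
v_y\ge\tfrac12U'(y+a_1),\qquad|v_x|+|v_t|+|v_{xx}|\le\eps^{1/2}\qquad\hbox{for }0\le y\le1,\ t\le t_* .
\ee
It holds for $t\le-2$. We shall deduce from it the same inequalities in strict form, so by continuity in time it holds as long as the solution exists. Unless otherwise stated, $0<y\le1$.

\step1{The normal profile}
By \eqref{H}, $|v-v_*|\le3\eps^{1/2}$. By \eqref{eqv}, the function $q=v_y$ satisfies
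\be\label{ode}
|q_y+q^p|\le C\big(|v_t|+|v_{xx}|+q^{p-2}v_x^2+\eps q+\eps q^{p-1}|v|\big)\le C\eps^{1/2}q^p .
\ee
Write $q=U'(\tilde d)$, that is, $\tilde d=\beta q^{1-p}$. Then $\tilde d=a$ at $y=0$, and
\be\label{dtilde}
\tilde d_y=1-q^{-p}(q_y+q^p).
\ee
So $\tilde d=(1+o(1))d$. Also $a\le Ca_1$ by \eqref{H}. It follows that
$$h\le C,\qquad a\le C\eps h,\qquad|Q|\asymp q\asymp d^{-\beta},\qquad0\le v\le Cyd^{-\beta}.$$
In the part $\{y\ge1\}$ of $\Omega_\psi$, the right-hand side of \eqref{forced} and its gradient are bounded, as are $\nabla u_*$ and $\Delta u_*$. The maximum principle for $|\nabla u|^2$, and comparison with $u_*\pm C(t+3)$, give $|\nabla u|+|u-u_*|\le C$ there.

\step2{Estimate of $r$}
For $\bar a\in\{0,a_1\}$ let $\bar v=U(y+\bar a)-\eps F$. Insert $\bar v$ into \eqref{eqv} and expand $|Q|^p$ around $U'(y+\bar a)e_2$. By \eqref{eqF}, the terms of order $\eps$ would cancel if $\bar a$ and $a_*$ were zero. Since $|F_y|\le Cy^{1-\beta}e^{2y}$, they add up to $O\big(\eps e^{2y}y^{-\beta}\min(1,a_1/y)^{1-\beta}\big)$. The other terms are $O\big(\eps^2e^{5y}(1+(y+\bar a)^{-1})\big)$. As $e^{5R}=\eps^{-1/2}$, we find for $0<y\le R$
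\be\label{resid}
|J^2\bar v_t-\Delta\bar v-\mathcal N(\bar v)-f|\le C\eps^{3/2}\big(1+y^{-(1+\beta)/2}+(y+\bar a)^{-1}\big).
\ee
Take a smooth function $\phi\ge\frac12$ on $(0,\infty)$, equal to $3-y-y^{(3-\beta)/2}$ for $y\le1$ and to $e^{20y}$ for $y\ge2$. Set $B=K\eps^{3/2}e^{K(t+2)}\phi(y)$, with $K$ large. Let $W=v-\bar v$ if $\bar a=a_1$, and $W=\bar v-v$ if $\bar a=0$. We claim that $W<B$ for $y\le R$ and $t\ge-2$.

This holds at $t=-2$, where $W\le0$. It holds at $y=R$, where $B\ge\eps^{-1/2}$. A first contact cannot occur at $y=0$: if $\bar a=a_1$ then $W\le0$ there, and if $\bar a=0$ then $W_y=+\infty$ there. At an interior first contact point, $J^2B_t-B_{yy}-\tilde bB_y-\tilde b_0B$ is at most the right-hand side of \eqref{resid}, where $\tilde b,\tilde b_0$ come from the mean value theorem for $\mathcal N$. If $y\ge1$, these coefficients are bounded by Step~1, and the expression is at least $(K/2-C)B$. If $y\le1$, then $|W|+|\nabla W|\le\eps$ at that point. Hence $\tilde b\ge(y+\bar a)^{-1}$ and $|\tilde b_0|\le C\eps(y+\bar a)^{-1}$, and the expression is at least $cK\eps^{3/2}\big(y^{-(1+\beta)/2}+(y+\bar a)^{-1}\big)$. Both cases are impossible for large $K$.

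Since $a_1\le C\eps^{1+\beta}$, the claim gives $|r|\le C\eps^{1/2}e^{20y}+C\eps^\beta y^{-\beta}$. In particular $|r|\le C\eps^{\beta/2}$ for $\eps^{1/2}\le y\le3$. With Step~1 we also get $u\ge0$. Away from $y=0$, the estimate \eqref{resid} also holds for all derivatives. Interior estimates for $\eps r=v-\bar v$, with $\bar a=0$, then bound each derivative of $r$ by $C(y_0)\eps^{\beta/2}$ for $y_0\le y\le2$. This proves all the derivative bounds below when $y\ge\frac12$.

\step3{First derivatives}
The linearization of \eqref{eqv} is
$$L=J^2\partial_t-\Delta-b\cdot\nabla-b_0,\qquad b=(b_1,b_2)=p|Q|^{p-2}Q+2A+E,\qquad b_0=(b-A)\cdot A .$$
By Step~1, $|b|\asymp b_2\asymp1/d$ and $|b_0|\le C\eps/d$. Let $\sD$ be a product of vector fields in $(x,t)$ whose coefficients depend only on $t$. Applying it to \eqref{eqv} gives
\be\label{diff}
L\sD v=\Gamma\cdot\sD A+Q\cdot\sD E+\sD f+R_1+R_2+R_3,\qquad\Gamma=(2+p|Q|^{p-2}v)Q+vE .
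\ee
Here $|\Gamma|\le Cd^{-\beta}$. The term $R_1$ is the sum of the expressions $(\nabla^l|\cdot|^p)(Q)[\sD_1Q,\dots,\sD_lQ]$ over all splittings of $\sD$ into $l\ge2$ nonempty subproducts. Summing over the splittings into two nonempty subproducts,
$$|R_2|\le C\sum\big(|\sD'A|+|\sD'E|\big)\big(|\sD''Q|+|\nabla\sD''v|+d^{-1}|\sD''v|\big).$$
Finally $R_3=J^2\partial_t\sD v-\sD(J^2v_t)$.

For $D\in\{\partial_x,\partial_t\}$, \eqref{diff} gives $|LDv|\le C\eps y^{\beta-1}d^{-\beta}$. On the other hand $Lv=f-(p-1)|Q|^p$. So for a suitable $C_0$, the function $B_0=C_0-v-y^{1+\beta^2}$ satisfies
\be\label{B0}
1\le B_0\le C,\qquad LB_0\ge c\big(d^{-1-\beta}+y^{\beta^2-1}\big)\ge c\,y^{\beta-1}d^{-\beta},
\ee
by Young's inequality. The maximum principle yields $|Dv|\le C\eps$. The interior gradient estimate on cylinders of radius $y/2$ then gives $|\nabla Dv|+|DQ|\le C\eps/y$.

Together with \eqref{H} and $a\le C\eps$, this shows $|v_{xx}|\le C\eps/d$. Hence \eqref{ode} improves to $|q_y+q^p|\le C\eps d^{\kappa-1}$ with $\kappa=0$. Once we know that $|v_{xx}|\le C\eps$, the same will hold with $\kappa=\mu$. Integrating \eqref{dtilde}, we obtain
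$$q=U'(d)+O(\eps d^\kappa),\qquad v=U(y+a)-U(a)+O(\eps yd^\kappa).$$
Put $\tilde F=F-F^0$. Then $v=U(y)-\eps(G+\tilde F)$, and $|\tilde F|\le Cy^{2-\beta}$, $|D\tilde F|\le Cy$, $|DD'\tilde F|\le C$. So
\be\label{Gprof}
G=\eps^{-1}\big[U(y)+U(a)-U(y+a)\big]+O(yd^\kappa).
\ee
The bracket is nonnegative and increasing in $a$, and it lies between $U(a)(1-(a/y)^\beta)$ and $U(a)$. This gives \eqref{B2} and \eqref{B3} with $\kappa$ in place of $\mu$. Taking $y=\eps^{1/2}$ we get $h=F^0+o(1)$, and \eqref{B1} is proved. In particular $a\le a_1$, so the first inequality in \eqref{H} is strict.

\step4{Weights}
Let $\zeta,\zeta'$ be two values of $(x,t)$. Use $|DG|\le C$ and \eqref{Gprof} at the height $y=ch(\zeta)$, with $c$ small. This gives
\be\label{lip}
h(\zeta)\le4h(\zeta')+C|\zeta-\zeta'| .
\ee
So $h$ is comparable to the Lipschitz function $\tilde h(\zeta)=\inf_{\zeta'}(h(\zeta')+|\zeta-\zeta'|)$. Let $\vr$ be the regularized distance \cite[Chapter~VI]{St} to the set $\{y\le-\tilde h\}$. Then $\vr\asymp h+y$. Its first derivatives in $(x,y,t)$ are bounded and its second derivatives are $O(1/\vr)$. Put
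$$z=\frac{y^{1-\beta}}{\eps\vr},\qquad\sw=\min\big(z^{\beta\theta},z^{-\theta}\big).$$
The weight $\sw$ is concentrated in the layer $y\asymp a$. Indeed,
\be\label{zw}
\frac1z\asymp\Big(\frac ay\Big)^{1-\beta}+\eps y^\beta,\qquad\sw\ge c\,\eps^\theta y^{\beta\theta},\qquad\frac1z\le C\eps^{1/2}y^\beta\ \hbox{ in the outer region.}
\ee
By \eqref{B1} and $|v-U(y)|\le C\eps\vr$,
\be\label{drift}
b=\frac{1+\beta}d\,e_2+O(\eps d^{\beta-1}),\qquad |yb-(1+\beta)e_2|+y^\beta|\Gamma-\Gamma_\infty|\le\frac Cz\quad\hbox{for }z\ge1 .
\ee
The following lemma is proved in the appendix. We set $\alpha_0=\beta^2\theta/2$.

\begin{lem}\label{lin}
{\rm(i)} Let $\mathcal Q_\rho$ be the part in $\{y>0\}$ of the backward parabolic cylinder of radius $\rho$ centered at a point with $y\le\frac12$. Then $d$ and $\vr$ vary by bounded factors on $\mathcal Q_{d/2}$. At the center,
$$y|\nabla W|\le C\sup_{\mathcal Q_{y/2}}\big(|W|+y^2|LW|\big),\qquad d|\nabla W|\le C\sup_{\mathcal Q_{d/2}}\big(|W|+y^{1-\beta}d^{1+\beta}|LW|\big),$$
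the second provided that $W=0$ for $y=0$.

{\rm(ii)} Let $0\le\alpha\le\alpha_0$, $s\le1$, and let $V$ be relatively open in $\{0<y<s,\ -2<t\le t_*\}$. Suppose that $LW\le K_1y^{-2}\vr^{-\alpha}\sw$ in $V$ and $W\le K_0$ on its parabolic boundary, with $K_0,K_1\ge0$. Then
$$W\le CK_0+CK_1\big(\vr^{-\alpha}\sw+\eps^\theta s^{\beta\theta/2}\big)\quad\hbox{in }V .$$

{\rm(iii)} Let $\alpha>0$ and let $\vr$ be small enough on $V$. If $K_2d^{-2-(1-\beta)\alpha}$ is added to the bound for $LW$ in {\rm(ii)}, the conclusion holds with $C(\alpha,\eps)K_2\vr^{-\alpha}$ added.
\end{lem}

\step5{Second derivatives}
Let $\Theta$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
$$W=D_2v+\eps\Theta(z)D_2F .$$
Then $W=\eps D_2r$ for $z\ge2$. Also $W=0$ for $y=0$ and for $t=-2$, and $|W|\le C\eps^{1+\theta}$ for $y=1$. We claim that
\be\label{cancel}
y^2\big|\Gamma\cdot D_2A+D_2f+\eps L\big(\Theta(z)D_2F\big)\big|\le C\eps\sw .
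\ee
Where $f\ne0$ we have $a\asymp a_*$, by \eqref{ends} and \eqref{B1}. For $z\le1$ the left-hand side is therefore at most $C\eps(y/d)^\beta\le C\eps\sw$. For $z\ge1$, use \eqref{drift} and the bound $|D_2F|+y|\nabla D_2F|+|\partial_tD_2F|\le C$. They give $LD_2F=(\partial_t-\mathcal B)D_2F+O(y^{-2}/z)$. If $1\le z\le2$, each term on the left of \eqref{cancel} is thus $O(\eps)$. If $z\ge2$, we may replace $\Gamma$ and $\Gamma_*$ by $\Gamma_\infty$ and drop $\tilde f$, with an error $O(\eps/z)$. What remains vanishes by \eqref{eqF}. This proves \eqref{cancel}.

Take first $D_2=D^2$ with $D=\partial_x$. By Step~3 and \eqref{coef},
$$y^2\big(|Q\cdot D_2E|+|R_2|+|R_3|\big)\le C\eps^2y^\beta\le C\eps\sw .$$
Hence $LW=R_1+O(\eps y^{-2}\sw)$. Now $R_1\ge0$ because $|\cdot|^p$ is convex. Lemma~\ref{lin}(ii) with $\alpha=0$, applied to $-W$, gives $D^2v\ge-C\eps$, that is, $D^2G\le C$. At fixed $y$ we also have $0\le G+Cy\le C\vr$, by \eqref{Gprof}. Taylor's formula with the increments $\pm c\vr^{1/2}$ now yields $|DG|\le C\vr^{1/2}$. By Lemma~\ref{lin}(i),
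\be\label{lev1}
|Dv|+d|\nabla Dv|+d|DQ|\le C\eps\vr^{1/2}.
\ee
Consequently
$$y^2|R_1|\le Cy^2d^{\beta-1}|DQ|^2\le C\eps z^{-1}(y/d)^{3-\beta}\le C\eps\sw .$$
Applying Lemma~\ref{lin}(ii) to $\pm W$, and then Lemma~\ref{lin}(i), we obtain
\be\label{lev2}
|W|\le C\eps(\sw+\eps^\theta),\qquad|D_2v|+y|\nabla D_2v|\le C\eps .
\ee
In particular $|v_{xx}|\le C\eps$. So \eqref{H} holds strictly, and Step~3 applies with $\kappa=\mu$.

It remains to prove \eqref{lev1} and \eqref{lev2} for the other derivatives when $t_*=t_1$. In Case II and for $D_2=\partial_t$, the terms $R_1,R_2,R_3$ vanish, and \eqref{lev2} follows from \eqref{cancel}. In Case I the argument above applies to $D=\partial_t$. The only change is that Taylor's formula is used for $t\le\frac34$. For $t\ge\frac34$ we have $\vr\ge c$ by \eqref{ends}, and Step~3 suffices. Finally, for $D_2=\partial_x\partial_t$ we bound $R_1$ by \eqref{lev1}, and $R_3=-(J^2)_xv_{tt}=O(\eps^2)$. So \eqref{lev2} holds again. In view of \eqref{zw}, this proves \eqref{B4}. \qed

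\section{Proof of Proposition~\ref{smooth}}

We differentiate repeatedly along the set where $\av G=\eta$. At each order, the highest derivatives of $\psi$ will act on themselves only through terms that are small near the singularity.

In this section $\eps$ and $g$ are fixed. Constants may depend on them, but not on $\sigma$. For each $\sigma>0$, $\psi$ is smooth, and so is $v$ up to $y=0$. In Case I let $\xi(t)$, $|t|\le\frac18$, be the inverse function of $\tau$, and put $Z=\partial_t+\xi'(t)\partial_x$. In Case II put $Z=\partial_x$. We call {\it base points} the points $(\xi(t),t)$ in Case I and $(x,0)$ in Case II. The field $Z$ is tangent to the set of base points.

Let $V_s=\{\vr<s\}$. For small $s$ we have $y<\frac12$ and $|t|<\frac18$ on $V_s$, so $f=0$ there. In Case I we also have $|x|<\frac18$, so $\eta=\eta(t)$. On $V_s$, with constants independent of $\eps$,
\be\label{hh}
h\asymp|x-\xi(t)|^2+\eta(t)\quad\hbox{(Case I)},\qquad h\asymp|t|+\eta(x)\quad\hbox{(Case II)}.
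\ee
Set $d_0=d_1=d$ and $d_2=y$. We prove the following statement by induction on $k$.

\smallskip
$(I_k)$ {\it We have $\|\psi\|_{k+2}\le C$. For each $\alpha>0$ there is $s>0$ such that
$$|Z^kD_iv|+d_i|\nabla Z^kD_iv|\le C\vr^{1-i/2-\alpha}\quad\hbox{in }V_s,\qquad i=0,1,2,\quad k+i\ge1 .$$
In Case I, moreover, $\|\xi\|_{C^{k+1}}\le C$, and $|Z^kD_2r|\le C$ in the outer part of $V_s$.}
\smallskip

By \eqref{lev1} and \eqref{lev2}, $(I_0)$ holds, even with $\alpha=0$. Let $k\ge1$ and assume $(I_j)$ for $j<k$. Fix $\alpha\in(0,\alpha_0]$ and a small $s_0>0$. We use the induction hypothesis in $V_{s_0}$, with exponents $\alpha'$ much smaller than $\alpha$. Put $\kappa_i=1-\frac i2-\alpha$ and
$$N_*=1+\|\psi\|_{k+2}+\|\xi\|_{C^{k+1}},\qquad N_i=\max_{D_i}\,\sup_{V_{s_0}}\vr^{-\kappa_i}\big(|Z^kD_iv|+d_i|\nabla Z^kD_iv|\big),$$
omitting $\xi$ in Case II. Let $\bar N_i=N_*+\sum_{j<i}N_j$ and $N=\bar N_3<\infty$. For $s\ll s_0$ write
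$$\cE=s^\kappa N+C_sN^{1-\beta}.$$
Here $\kappa=\kappa(p)>0$ is small, and $C_s\ge1$ may depend on $s$, whereas $C$ may not. We shall prove that
\be\label{goal}
N_*\le C\cE,\qquad N_i\le C(\bar N_i+\cE),\quad i=0,1,2 .
\ee
Then $N\le C\cE$, and a small enough $s$ gives $N\le C$.

\step1{Estimates away from the singularity}
On $\{\vr\ge s/2\}$ the function $u$, in the coordinates $(x,y)$, solves $J^2u_t=\Delta u+J^{2-p}|\nabla u|^p+E\cdot\nabla u$, with $c\le|\nabla u|\le C_s$. The coefficients are independent of time, and bounded in $C^{k+\beta}$ by $(I_{k-1})$ and \eqref{M1}. We differentiate in $t$ and then use elliptic Schauder estimates at fixed time. On $V_{s_0}\cap\{\vr\ge s\}$ this bounds each $\partial_t^ju$ in $C^{k+2+\beta}$. Interior estimates also bound $y\nabla^{k+3}\partial_t^ju$.

Now $v=e^{-\lambda}u$, where $|u|\le C_sy$, and $y^i|\nabla^{k+1+i}\lambda|\le CN^{1-\beta}$ by \eqref{M2} and harmonicity. The coefficients of $Z^k$ involve only $\xi',\dots,\xi^{(k)}$. Hence the expressions in the definition of $N_i$ are at most $C_sN^{1-\beta}$ where $\vr\ge s$.

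Likewise, suppose that $\eta\ge s$ at $(x,\tau(x))$ in Case I, or at $x$ in Case II. Then all derivatives of $S$ are bounded by $C_s$ near that point. Since $S_{tt}\le-\frac12$ there in Case I, all derivatives of $\psi$, $\tau$ and $\xi$ at the corresponding points are bounded by $C_s$. So it suffices to prove \eqref{goal} where $\vr$, or $\eta$, is less than any fixed multiple of $s$.

\step2{The differentiated equation}
Let $\se=\vr d^{\beta-1}$. Then $\se\le C$, $\se(y/d)^\beta\le C\sw$ and $d\le C\vr$. We claim that in $V_{s_0}$
\begin{gather}
|LZ^kD_iv|\le C\vr^{\kappa_i}y^{\beta-1}d^{-1-\beta}\big(\bar N_i\se+Nd^\mu\big),\qquad i=0,1,\label{L01}\\
y^2|LZ^kD_2v-\Gamma\cdot Z^kD_2A|\le C\vr^{-\alpha}\sw\big(\bar N_2+Ny^{\beta/2}\big).\label{L2}
\end{gather}
There is one {\it exceptional case}, namely Case II with $D_2=\partial_t$. There the term $Cy^2d^{-2-(1-\beta)\alpha}$ must be added to the right-hand side of \eqref{L2}.

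By \eqref{M1} and \eqref{M2}, for $j\le k$,
$$|Z^jD_iA|\le CA_i,\qquad|Z^jD_iJ^2|+|Z^jD_iE|\le CA_{(i-1)_+},$$
with an additional factor $N_*$ if $j=k$. For $i\le1$, the function $Z^jD_iv$ vanishes at $y=0$, so its gradient bound improves its size bound by a factor $y/d$. Using this, $|v|\le Cyd^{-\beta}$ and Leibniz' rule, we get
$$|Z^jD_iQ|\le C\vr^{\kappa_i}/d_i,\qquad j\le k,\quad j+i\ge1,$$
with an additional factor $\bar N_{i+1}$ if $j=k$. If $j<k$, then $\alpha$ can be replaced here by $\alpha'$, and by $0$ if $j=0$.

We use \eqref{diff} with $\sD=Z^kD_i$. In each product, at most one factor carries $Z^k$, and then the others carry no $Z$. In $R_1$, such a factor is $Z^kD_{i'}Q$ with $i'<i$. Since $|Z^jD_{i'}Q|/|Q|\le C\vr^{\kappa_{i'}-1}\se\,d/d_{i'}$, with the same conventions, and $|Q|^p\se\asymp\vr/d^2$, we obtain
$$|R_1|\le C\bar N_i\,\vr^{\kappa_i}\se/(d\,d_i).$$
A term of $R_2$ in which the coefficient receives $D_{i'}$ is bounded, for $i'=0,1,2$ respectively, by
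$$CN\vr^{\kappa_i}/d_i,\qquad CN\vr^{\kappa_i}y^{\beta-1}/d,\qquad C\bar N_2\,\vr^{-\alpha}y^{-2}\se(y/d)^\beta .$$
Also $|\Gamma\cdot\sD A|\le CNA_id^{-\beta}$ and $|Q\cdot\sD E|\le CNA_{(i-1)_+}d^{-\beta}$.

Outside the exceptional case we have $|R_3|\le CN\vr^{\kappa_i}/d_i$. Indeed, in Case I,
\be\label{comm}
[\partial_t,Z^k]=\sum_{j=1}^k\binom kj\xi^{(j+1)}\partial_xZ^{k-j}.
\ee
The other terms of $R_3$ have a derivative on $J^2$. The only ones not directly controlled are $(Z^jJ^2)Z^{k-j}\partial_tD_2v$ with $j\ge1$. In these, $Z^jJ^2$ is bounded and we write $\partial_t=Z-\xi'\partial_x$. In Case II with $D_i=\partial_x^i$, $R_3$ involves only $\partial_x^lv_t$ with $l\le k+i-1$. This is $O(N\vr^{-\alpha})$ for $l\le k$ and $O(N\vr^{-\alpha}/y)$ for $l=k+1$. These bounds, with \eqref{zw}, give \eqref{L01} and \eqref{L2}.

In the exceptional case $|R_3|\le C\sum_{j<k}|\partial_x^jv_{tt}|$. Rescale the cylinder $\mathcal Q_{d/2}$ to unit size, with $d$ and $\vr$ frozen at its center. Then $d^{\beta-1}v$ solves an equation of the same form, with $|Q|\asymp1$. For $j<k$, the functions $\partial_x^j(A,J,E)$ are bounded in $C^\beta$. The functions $d^{\beta-1}\partial_x^jv$ and $\partial_x^jv_t$ are $O(\vr^{-\alpha'})$ and vanish at $y=0$; here the derivatives are those in the original variables. Apply Schauder estimates successively for $j=0,\dots,k-1$, first to the equation for $\partial_x^jv$ and then to $\partial_x^j(Lv_t)=0$. They bound the rescaled $C^{2+\beta,1+\beta/2}$ norms of these functions, on smaller cylinders, by $C\vr^{-C\alpha'}$. So $|\partial_x^jv_{tt}|\le C\vr^{-C\alpha'}d^{-2}\le Cd^{-2-(1-\beta)\alpha}$, as claimed.

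\step3{The highest derivatives in the outer region}
Let $W=Z^kD_2v+\eps\Theta(z)Z^kD_2F$. We have
$$|Z^kD_2F|+y|\nabla Z^kD_2F|+y|\partial_tZ^kD_2F|+y\big|[\partial_t,Z^k]D_2F\big|\le CN_* .$$
So the proof of \eqref{cancel} gives $y^2|\Gamma\cdot Z^kD_2A+\eps L(\Theta(z)Z^kD_2F)|\le CN_*\sw$. Thus $y^2|LW|$ is bounded by the right-hand side of \eqref{L2}. Moreover $W=0$ for $y=0$. Where $\vr=s$ we have $|W|\le C_sN^{1-\beta}$, by Step~1 and because $\Theta(z)\ne0$ there only for $y\ge1/C_s$. Lemma~\ref{lin}(ii) and \eqref{zw} give
\be\label{out}
|W|\le C(\bar N_2+\cE)\vr^{-\alpha}\quad\hbox{in }V_s,\qquad\quad|Z^kD_2r|\le C\cE\quad\hbox{in the outer part of }V_s .
\ee
In the exceptional case we use Lemma~\ref{lin}(iii), and the second bound becomes $C\cE\vr^{-\alpha}$. The first bound and Lemma~\ref{lin}(i) prove \eqref{goal} for $N_2$.

\step4{Estimate of $N_*$}
By \eqref{flat}, all derivatives of $\eta$ are $O(\eta^{1-\alpha'})$ and those of $\log\eta$ are $O(\eta^{-\alpha'})$. By \eqref{avg}, for any function $\phi$,
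\be\label{avg2}
|Z^j\av\phi-\av{Z^j\phi}|\le C\eta^{-\alpha'}\sum_{l<j}\,\sup_{\eta\le y\le2\eta}|Z^l\phi| .
\ee
For $i\le1$ and $j\le k$, \eqref{M1} gives $|Z^jD_i\tilde F|\le Cy$, with a factor $N_*$ if $j=k$. So $|Z^jD_iG|\le C\vr^{1-i/2-\alpha'}$ for $j<k$, and $|Z^kD_iG|\le CN\vr^{\kappa_i}$. We work at a base point with $\eta\le cs$.

In Case I, \eqref{touch} shows that $\av G-\eta$ vanishes with its gradient at the base points. There,
$$\av G=\eta,\qquad\av{G_x}=0,\qquad\av{G_t}=\eta'-(\log\eta)'\av{y\partial_yG}.$$
Apply $Z^k$ to these identities, and $Z^{k+1}$ to the last two. Note that $|Z^{k+1}G|=|Z^k(G_t+\xi'G_x)|\le CN\vr^{\kappa_1}$. Using \eqref{avg} and \eqref{avg2}, we find
\begin{gather}
|\av{Z^kD_iG}|\le C\cE\eta^{\kappa_i},\qquad i=0,1,\label{mod0}\\
|\av{Z^{k+1}D_1G}|\le C+CN\eta^{1/4}\le C\cE .\label{mod1}
\end{gather}
By Leibniz' rule and the induction hypothesis, in the outer region
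$$Z^{k+1}D_1G=Z^kD_1G_t+\xi'Z^kD_1G_x+\xi^{(k+1)}D_1G_x+O(1).$$
Insert $G=P^0+\psi-r$ and use \eqref{out}. For $D_1=\partial_t$ the function $\psi$ drops out, and $\av{G_{xt}}\le-\frac12$ by \eqref{B4}. So \eqref{mod1} gives $|\xi^{(k+1)}|\le C\cE$. For $D_1=\partial_x$ it then gives $|(\xi')^{k+1}\psi^{(k+2)}|\le C\cE$.

In Case II we apply $\partial_x^k$ and $\partial_x^{k+2}$ to the identity $\av G=\eta$ at $t=0$. The first gives \eqref{mod0} for $i=0$. The second gives $|\psi^{(k+2)}-\av{Z^kr_{xx}}|\le C\cE$, and we use \eqref{out}. In both cases $N_*\le C\cE$.

\step5{Estimate of $N_0$ and $N_1$}
Now let $W=Z^kD_iv$ with $i\le1$. By the definition of $N$ and \eqref{comm}, $|W_{xx}|+|W_t|\le CN\vr^{-\alpha}y^{-i}$. By \eqref{drift}, $|b_1W_x|+|b_0W|\le CN\vr^{\kappa_i}d^{\beta-2}$. So \eqref{L01} becomes an ordinary differential equation on each vertical line:
$$W_{yy}+b_2W_y=\mathcal R,\qquad|\mathcal R|\le C\vr^{\kappa_i}(yd)^{-1}\big(\bar N_i\se+Nd^\mu\big).$$
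By \eqref{drift}, it has an integrating factor $\mathcal I\asymp d^{1+\beta}$, and
\be\label{intf}
\mathcal I(y)W_y(y)=\mathcal I(a)W_y(a)+\int_a^y\mathcal I\mathcal R .
\ee
We have $a|W_y(a)|\le CNh^{\kappa_i}$, and $\se\le C(a/y)^{\mu/2}+Cy^\mu$ for $y\ge a$. In the outer region, where $\vr\asymp y$ and $a\le Cy^\gamma$, it follows that
\be\label{up}
y|W_y|\le CNy^{\kappa_i}\big((a/y)^{\mu/2}+y^\mu\big)\le CNy^{\kappa_i+\kappa}.
\ee

We claim that $|W|\le C\cE y^{\kappa_i}$ at the points of $V_s$ with $y\ge ch$, for any fixed $c$ independent of $\eps$. By \eqref{hh}, the segments used below lie in the outer region. There $|Z^kD_2v|\le C\cE\vr^{-\alpha}$, by Steps~1, 3 and~4.

Above a base point the claim follows from \eqref{mod0} by integrating \eqref{up}, for $i=0,1$ in Case I and for $i=0$ in Case II. In Case I we pass to a general point by Taylor's formula in $x$, of order $2-i$, over a distance $|x-\xi(t)|\le Cy^{1/2}$. In Case II we obtain the claim for $i=0$ by integrating $Z^kv_t$ over a time $|t|\le Cy$. For $i=1$ we then interpolate between $Z^kv$ and $Z^kv_{xx}$ on an $x$-interval of length $y^{1/2}$, on which $h\le Cy$. The claim is proved.

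For $0\le y\le h$ we have $\vr\asymp h$. By \eqref{intf} and $W(0)=0$, $W$ is the sum of a monotone function vanishing at $0$ and a function bounded by
$$C\int_0^hy|\mathcal R|\,dy\le Ch^{\kappa_i}\int_0^h\big(\bar N_i\,hd^{\beta-2}+Nd^{\mu-1}\big)\,dy\le Ch^{\kappa_i}\big(\bar N_i+Nh^\mu\big).$$
With the claim at $y=h$, this yields $|W|\le C(\bar N_i+\cE)\vr^{\kappa_i}$ at all heights. The gradient bound follows from \eqref{L01} and Lemma~\ref{lin}(i).

This proves \eqref{goal}. Hence $N\le C$ and, with \eqref{out}, $(I_k)$ holds. \qed

\section{Appendix: proof of Lemma~\ref{lin}}

(i) At two points of $\mathcal Q_{d/2}$, \eqref{lip} gives $a'\le Ca+C\eps d$ and $a\le Ca'+C\eps d$, where $d$ is the value at the center. So $d$ varies by a bounded factor. The same follows for $\vr$, which is Lipschitz and at least $cd$. The first estimate is the rescaled interior gradient estimate.

For the second one, rescale so that $d=1$ at the center, and normalize the supremum to $1$. Then $|b|+|b_0|\le C$ and $|LW|\le Cy^{\beta-1}$. By the first estimate, we may assume that the center is close to $y=0$. For a nearby boundary point $(x_0,0,t_0)$, consider
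$$K\big(y-y^{1+\beta}+|x-x_0|^2+t_0-t\big)$$
on the backward half-cylinder of radius $y_0$ at that point. If $y_0$ is small and then $K$ is large, this function dominates $|W|$ on the parabolic boundary, and its image under $L$ dominates $|LW|$. Hence $|W|\le Cy$, and the first estimate concludes the proof.

(ii) By \eqref{zw} and \eqref{drift}, $0\le yb_2\le3$. Moreover there is $M_0$, independent of $\eps$, such that
$$yb_2\le\tfrac12\quad\hbox{if }\log z\le-M_0,\qquad\quad yb_2\ge1+\tfrac\beta2\quad\hbox{if }\log z\ge M_0 .$$
Define a positive continuous function $\mathcal G(\zeta)$ as follows. It equals $C_0-\cosh(3\gamma^2\zeta)$ for $|\zeta|\le M_0$, a multiple of $e^{\beta\theta\zeta}$ for $\zeta\le-M_0$, and a multiple of $e^{-\theta\zeta}$ for $\zeta\ge M_0$. For large $C_0$, $\mathcal G'$ jumps downwards at $\pm M_0$. Near these points $\mathcal G$ is thus the minimum of two smooth functions, which is allowed for a supersolution. On each of the three pieces, at $\zeta=\log z$,
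\be\label{Gineq}
-(1-\beta)^2\mathcal G''+(1-\beta)(1-yb_2)\mathcal G'\ge c\,\mathcal G .
\ee
Let $B_1=\vr^{-\alpha}\mathcal G(\log z)\asymp\vr^{-\alpha}\sw$. If $\vr$ were constant and $b_0=0$, then $y^2\vr^\alpha LB_1$ would be the left-hand side of \eqref{Gineq}. The derivatives of $\vr$ and the term $b_0$ contribute $O(y/\vr)B_1$ to $y^2LB_1$. This error matters only where $y\ge c\vr$. There $\log z\ge M_0$ and $B_1\le C\eps^\theta y^{\kappa}$, with $\kappa=\beta\theta-\alpha$. Thus
$$y^2LB_1\ge c\,\vr^{-\alpha}\sw-C\eps^\theta y^\kappa\,{\bf 1}_{\{\log z\ge M_0\}} .$$
Next let $B_2=\eps^\theta(s^\kappa-y^\kappa)$. Then
$$y^2LB_2=\eps^\theta\big[\kappa(\kappa-1+yb_2)y^\kappa+O(\eps y)\big].$$
Where $\log z\ge M_0$, this is at least $c\eps^\theta y^\kappa$. Elsewhere it is at least $-C\eps^\theta y^\kappa\ge-C\eps^\theta\vr^{-\alpha}\sw$, because $\sw\ge cy^{(1-\beta)\beta\theta}$ there and $\kappa\ge(1-\beta)\beta\theta$. For a large constant $C_1$ and small $\eps$ we get $y^2L(B_1+C_1B_2)\ge c\vr^{-\alpha}\sw$. We conclude by comparing $W$ with $K_0B_0+CK_1(B_1+C_1B_2)$, where $B_0$ is given by \eqref{B0}, and by noting that $\kappa\ge\beta\theta/2$.

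(iii) Define $B_3$ like $B_1$, with $e^{-\alpha\zeta}$ in place of $e^{-\theta\zeta}$ and a larger $C_0$. Then \eqref{Gineq} still holds, with $c=c(\alpha)$. Where $\log z\ge M_0$, $B_3$ is a constant multiple of $y^{-(1-\beta)\alpha}$, so no derivative of $\vr$ appears. Elsewhere $y/\vr\le C\vr^{\gamma-1}$ is small. Hence, for small $\vr$,
$$LB_3\ge cy^{-2}B_3\ge c\,d^{-2-(1-\beta)\alpha},\qquad0\le B_3\le C\vr^{-\alpha},$$
with constants depending on $\alpha$ and $\eps$. It suffices to add $CK_2B_3$ to the comparison function. \qed

\end{document}
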